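\documentclass[oneside,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\dell}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sP}{\mathsf P}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Instability of vortex pairs]{Nonlinear instability of vortex-pair solutions of the incompressible Euler equations in $\R^2$}
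\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{vortex pair} is a travelling wave of the planar Euler equations made of two cores of opposite sign. The known nonlinear stability theorems for such waves assume that the vorticity is odd across the line of travel. We prove that, without symmetry, smooth well-separated pairs are nonlinearly unstable, even modulo rotations and translations. Let $U_d$ be the pair whose cores lie at distance $d$ and have a given smooth monotone profile, constant near its centre. For any $d_0>d_1$ above a fixed threshold, there are smooth perturbations of $U_{d_0}$, arbitrarily small in $L^\infty$ and supported in a fixed disc, whose evolution comes arbitrarily close to a rigid copy of $U_{d_1}$. If the support is not restricted, the perturbation can be taken small in any given Sobolev norm. The energy is removed by a second, arbitrarily weak pair through a long sequence of distant encounters, as in Fermi acceleration.
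\end{abstract}

\maketitle

\section{Introduction}

We study the motion of an ideal fluid in the plane, described by the vorticity equation
\begin{equation}\label{euler}
\omega_t+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Psi=(\Psi_{x_2},-\Psi_{x_1}),\qquad \Psi=(-\Delta)^{-1}\omega .
\end{equation}
We identify $\R^2$ with $\C$, so that the Biot--Savart law reads
\[
\overline{u(x)}=\frac1{2\pi i}\int\frac{\omega(x')}{x-x'}\,dx' .
\]
Data in $C_c^\infty(\R^2)$ give global smooth solutions, which depend continuously on the data \cite{MB}. These solutions conserve $\int x\omega$, $\int|x|^2\omega$ and the energy
\[
E[\omega]=-\frac1{8\pi^2}\iint\log|x-x'|\,\omega(x)\omega(x')\,dx\,dx'.
\]

\medskip
Vorticity concentrated near points $\xi_j$, with circulations $2\pi m_j$, follows the Kirchhoff--Routh system $\dot\xi_j=i\sum_{l\ne j}m_l/(\bar\xi_j-\bar\xi_l)$ on bounded time intervals \cite{MP,DDMW}. Two point vortices with $m_1=-m_2=1$ at distance $d$ translate with speed $1/d$. Travelling waves of \eqref{euler} of this type were constructed in \cite{Norbury,Turkington,Burton,SVS}. D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP1} obtained fine expansions and smooth dependence on $d$. In \cite{DDMP2} they used these to build a symmetric solution made of two pairs that separate as $t\to\infty$.

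\medskip
The basic dynamical question is whether a vortex pair is stable. Burton, Nussenzveig Lopes and Lopes Filho \cite{BNL} proved orbital stability of energy maximizers among vorticities that are odd in $x_2$ and nonnegative for $x_2>0$. This theory now covers concentrated pairs, the Lamb dipole and other families \cite{Wang,CQZZ,AC,AJQZ}, as well as symmetric quadrupoles \cite{CJY}. For the Lamb dipole the sign condition was recently removed \cite{ACJQ}. All these results assume odd symmetry. Without it a pair can turn, so stability must be understood modulo all rigid motions. In that setting the available results are linear \cite{LSZ,NV}, they find no exponential instability, and the nonlinear problem is described as open in \cite{LSZ,ACJQ}.

\medskip
We show that for well-separated pairs the answer is negative. Fix a radial, radially nonincreasing profile
\begin{equation}\label{profile}
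W\in C_c^\infty(B_1),\qquad \int W=2\pi,\qquad W\ \text{constant near }0 .
\end{equation}
For large $d$, Proposition \ref{pair} gives a smooth travelling wave
\begin{equation}\label{Ud}
U_d(x)=W_d^+\big(x-\tfrac{id}2\big)-W_d^-\big(x+\tfrac{id}2\big),\qquad W_d^\pm=W+O(d^{-2}),
\end{equation}
with speed $c(d)=d^{-1}+O(d^{-3})$. Here $W_d^\pm$ are rearrangements of $W$ with centre of mass $0$. The rescaling $\ve^{-2}U_{2q/\ve}(x/\ve)$ is a pair concentrated at $(0,\pm q)$, as in \cite{DDMP1}. The pair is stable in the energetic sense: it strictly maximizes $E$ among small deformations of the cores that keep their centres fixed.

\medskip
Our main result is the following.

\begin{theorem}\label{main}
There is $d_*>0$, depending only on $W$, with the following properties. Let $d_0>d_1\ge d_*$ and $\sigma>0$.

\smallskip\noindent
{\rm(a)} There exist a solution $\omega$ of \eqref{euler} with $\omega(0)\in C_c^\infty(B_{11d_0})$, a time $T>0$ and a rigid motion $\mathcal G$ such that
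\[
\|\omega(0)-U_{d_0}\|_{L^\infty}\le\sigma,\qquad \|\omega(T)-U_{d_1}\circ\mathcal G\|_{L^1\cap L^\infty}\le\sigma .
\]

\noindent
{\rm(b)} For every $k$ there exist a solution with $\omega(0)\in C_c^\infty(\R^2)$, a time $T>0$ and a rigid motion $\mathcal G$ such that
\[
\|\omega(0)-U_{d_0}\|_{W^{k,1}\cap W^{k,\infty}}+\|\omega(T)-U_{d_1}\circ\mathcal G\|_{W^{k,1}\cap W^{k,\infty}}\le\sigma .
\]
Statement {\rm(b)} also holds when $d_1>d_0\ge d_*$.

\smallskip\noindent
In particular, every $U_d$ with $d>d_*$ is orbitally unstable modulo rotations and translations.
\end{theorem}

The perturbation in (a) is small in every weighted $L^p$ norm, so it changes the energy, impulse and angular impulse arbitrarily little. Even so, the pair loses the energy $\log(d_0/d_1)+O(d_1^{-2})$, and its speed is multiplied by about $d_0/d_1$. This factor can be as large as we wish if $d_0$ is large.

\begin{remark}
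We do not obtain smallness in $C^k$ and support in a fixed disc at the same time. The perturbations have a small but nonzero total circulation. The last condition in \eqref{profile} lets us write the level curves as graphs. It excludes the power profiles of \cite{DDMP1}, and we make no claim about those or about the Lamb dipole.
\end{remark}

We now describe the mechanism. To the main pair $A$ we add a weak pair $B$, and we unbalance both slightly. The total circulations of $B$ and $A$ are $2\pi\gamma$ and $2\pi\delta$, with $\delta=\gamma^{10}$ and $\gamma\to0$. The pairs then move on circles with radii of order $\gamma^{-1}$ and $\delta^{-1}$. Once per revolution, $A$ passes $B$ at a distance of order $\gamma^{-1}$.

In the encounters we use, the exchange of energy vanishes at first order. At second order it has size $\gamma^4$, and its sign depends on the phase of $B$. Between encounters $B$ makes about $\gamma^{-9}$ turns, so a change of size $\gamma^4$ in its width moves the next phase by about $\gamma^{-5}$. All the phases can therefore be selected by shooting. A pair of strength $\nu$ stores the energy $\nu^2\log(\text{width})$. Hence $B$ can absorb an energy of order one by becoming very wide, while its vorticity stays small.

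\medskip
The process takes a time of order $\gamma^{-14}$, during which the cores must be controlled to high precision. For general configurations of nearly radial vortices of radius $\ve$, the longest confinement time we know of is $\ve^{-1}|\log\ve|^{-1/2}$, due to Meyer \cite{Meyer}. We obtain control for arbitrary polynomial times in our setting. The tool is an adiabatic invariant for the deformations of the cores, built from the gap between their positive and negative frequencies.

\medskip
Several ideas come from earlier work. Contour dynamics for smooth vorticity is used in \cite{CCG}, and its Hamiltonian structure goes back to \cite{MW}. Lemma \ref{smooth} is in the spirit of \cite{EM}. Lemma \ref{coercive} is a form of Arnold's coercivity for monotone vortices, see \cite{GS}. Slow manifolds and adiabatic projections to all orders are classical \cite{MacKay,Nenciu}. The backward integration in Section \ref{secproof} follows the idea of \cite{DDMP2}. The shooting argument is of anti-integrable type \cite{AA}, and the resulting drift is akin to Arnold diffusion \cite{Arnold}. Chaotic collisions of two point-vortex pairs were studied in \cite{EA}.

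\medskip
Section \ref{secpair} sets up the contour equations and constructs $U_d$. Section \ref{secadiab} constructs a slow manifold for two distant pairs and proves its stability. Section \ref{secint} computes the exchange of energy. Section \ref{secproof} proves Theorem \ref{main}.

\section{The Vortex Pair}\label{secpair}

\subsection{Contour Dynamics for Two Pairs}
Put $d\mu=-W'(r)\,dr$ and fix $r_0>0$ with $\operatorname{supp}\mu\subset(r_0,1)$. Let $\A=[r_0,1]\times\R/2\pi\mathbb Z$. We write $|v|_\mu$ for the norm of $L^2(d\theta\,d\mu)$. An operator is called \emph{regular} if it has a smooth kernel with respect to $d\theta\,d\mu$.

For $\eta$ small in $H^4(\A)$, with zero mean in $\theta$, let
\[
z_\eta(r,\theta)=(r^2+2\eta)^{1/2}e^{i\theta},\qquad W_\eta=\int\mathbf 1_{\mathcal D_\eta(r)}\,d\mu(r),\qquad \Psi_\eta=(-\Delta)^{-1}W_\eta ,
\]
where $\mathcal D_\eta(r)$ is the region enclosed by $z_\eta(r,\cdot)$. It has area $\pi r^2$, so $W_\eta$ is a rearrangement of $W$. Its centre of mass is $0$ exactly when
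\begin{equation}\label{com}
\iint(r^2+2\eta)^{3/2}e^{i\theta}\,d\theta\,d\mu=0 .
\end{equation}

\begin{lemma}\label{smooth}
There is $c_0>0$ such that, for all $k\ge4$, the maps $\eta\mapsto\Psi_\eta\circ z_\eta$ and $\eta\mapsto(\nabla\Psi_\eta)\circ z_\eta$ are smooth from $\{\eta\in H^k:\|\eta\|_{H^4}<c_0\}$ to $H^k(\A)$. The derivative of the first is $v\mapsto-a_\eta v+G_\eta v$, where $a_\eta$ is the angular velocity of the fluid at $z_\eta$ and
\[
G_\eta v(r,\theta)=-\frac1{2\pi}\iint\log|z_\eta(r,\theta)-z_\eta(r',\theta')|\,v(r',\theta')\,d\theta'\,d\mu(r').
\]
The operator $G_\eta$ on $L^2(d\theta\,d\mu)$ is continuous in $\eta\in H^4$. For smooth $\eta$ and $l\ge0$ we have $\|G_\eta v\|_{H^{l+1}}\le C\|W'v\|_{H^{l-1}}$, with smooth dependence on $\eta$.
\end{lemma}

\begin{proof}
Extend $\eta$ by a fixed extension operator to a function supported in a slightly larger annulus. Then $z_\eta$ is a diffeomorphism of the plane, equal to the identity off a compact set, and $W_\eta=W\circ z_\eta^{-1}$. If $\phi=(-\Delta)^{-1}h$, then $\tilde\phi=\phi\circ z_\eta$ satisfies
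\[
\tilde\phi=(-\Delta)^{-1}\tilde h+(-\Delta)^{-1}\operatorname{div}(\mathbf M\nabla\tilde\phi),\qquad \tilde h=(h\circ z_\eta)\det\nabla z_\eta .
\]
The matrix $\mathbf M$ is small, compactly supported, and a smooth function of $(\eta,\nabla\eta)$. This is a linear equation for $\nabla\tilde\phi$ on a fixed disc. It is uniquely solvable in $L^2$ by a Neumann series, and in $H^{k-1}$ by elliptic regularity. Its solution operator therefore depends smoothly on $\eta$.

For $h=W_\eta$ and $h=\nabla W_\eta$, the function $\tilde h\in H^{k-1}$ is smooth in $\eta$. This proves the first claim. A variation $v$ of $\eta$ sweeps the area $v\,d\theta$, which gives the formula for the derivative. Finally, $G_\eta v$ is the solution $\tilde\phi$ for $\tilde h=|W'|v/r$.
\end{proof}

We consider vorticities with four cores,
\begin{equation}\label{ansatz}
\omega=\sum_{j=1}^4\kappa_jW_{\eta_j}\Big(\frac{x-\xi_j}{\ve_j}\Big),\qquad
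\begin{aligned}
(\kappa_j)&=\big(1+\delta_A,\,-1,\,\alpha(1+\delta_B),\,-\alpha\big),\\
(\ve_j)&=(1,1,\varrho,\varrho),
\end{aligned}
\end{equation}
where $\alpha,\varrho\in(0,1]$ and each $\eta_j$ satisfies \eqref{com}. Cores $1,2$ form the pair $\omega_A$ and cores $3,4$ form the pair $\omega_B$. Put
\[
\nu=\alpha\varrho^2,\qquad\delta=\delta_A,\qquad\gamma=\nu\delta_B .
\]
The total circulations of the pairs are $2\pi\delta$ and $2\pi\gamma$.

Write $z_j=z_{\eta_j}$. As long as the transported contours remain graphs, \eqref{euler} is equivalent to the following system. The velocity $\dot\xi_j$ is the vorticity-weighted mean of $u$ over core $j$, and
\begin{equation}\label{contour}
\dell_t\eta_j=\dell_\theta\psi_j,\qquad \psi_j=\ve_j^{-2}\Psi(\xi_j+\ve_jz_j)-\ve_j^{-1}\Im\big(\overline{\dot\xi_j}\,z_j\big).
\end{equation}
Let $a_j$ and $b_j/|z_j|$ be the angular and radial velocities of the rescaled relative flow at $z_j$. Then
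\begin{equation}\label{ab}
\dell_\theta\psi_j=b_j-a_j\dell_\theta\eta_j,\qquad \dell_r\psi_j=-a_j(r+\dell_r\eta_j).
\end{equation}
By Lemma \ref{smooth}, $a_j$, $b_j$ and $\psi_j$ are smooth maps from $H^k$ to $H^k$.

Let $\mathcal V^k$ be the space of $v\in H^k(\A)$ with zero mean in $\theta$ and $\iint rve^{i\theta}d\theta\,d\mu=0$. Let $\Pi$ be the projection onto $\mathcal V^k$ that removes the mean and multiples of $re^{\pm i\theta}$. It commutes with $\dell_\theta$. We use $g=\Pi\eta$ as a coordinate on the manifold \eqref{com}. Thus $\eta=g+r\Re(\chi(g)e^{i\theta})$, with $\chi$ smooth and vanishing to second order at $0$.

The slow variables are $y=(\zeta_A,\zeta_B,w,\delta_A,\delta_B)$, where
\[
\zeta_A=\xi_1-\xi_2,\qquad\zeta_B=\frac{\xi_3-\xi_4}\varrho,\qquad D=\xi_2-\xi_4,\qquad w=\frac1D .
\]
We set $\lambda=|w|+|\delta_A|+|\delta_B|$, and write $y^\flat$ for $y$ with $w$ replaced by $0$. The system becomes
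\begin{equation}\label{system}
\dell_tg=F(y,g),\qquad\dot y=S(y,g),\qquad F_j=\dell_\theta\Pi\psi_j .
\end{equation}

The functions $F$ and $S$ are smooth in $y$ up to $w=0$, and in $\varrho$ up to $\varrho=0$. Indeed, the field of another core has a smooth kernel, and $\dot\xi_j$ removes its mean over core $j$. The velocity gradient that one pair induces on the other is $O(|w|^2\lambda)$. Moreover, the two cores of a balanced pair give each other the same mean velocity, whatever their shapes. Hence, for every $g$ and uniformly in $\varrho$,
\begin{equation}\label{slow}
\dot\zeta_A,\ \dot\zeta_B=O(|\delta_A|+|\delta_B|+|w|^3),\qquad \dot w=-w^2\dot D,
\end{equation}
and $F$, $\dot\zeta_A$, $\dot\zeta_B$ change by $O(|w|^2\lambda)$ when $y$ is replaced by $y^\flat$. At $w=0$ the pairs are uncoupled.

\subsection{The Travelling Wave}
Write $r_<$ and $r_>$ for the smaller and larger of $r,r'$. At $\eta=0$ the angular velocity is
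\[
\Omega(r)=\frac1{2r^2}\int r_<^2\,d\mu(r')>0,
\]
and $G_0$ acts on the Fourier mode $l\neq0$ with kernel $\frac1{2|l|}(r_</r_>)^{|l|}$.

\begin{lemma}\label{coercive}
For $v\in\mathcal V^0$ we have $\iint(\Omega v^2-vG_0v)\,d\theta\,d\mu\ge c|v|_\mu^2$.
\end{lemma}

\begin{proof}
On a mode $|l|=1$ with coefficient $rf(r)$, the form is a positive multiple of
\[
\iint r_<^2\,|f(r)-f(r')|^2\,d\mu(r)\,d\mu(r').
\]
It is nonnegative, and it is coercive under the constraint $\int r^2f\,d\mu=0$ because $r_<\ge r_0$. For $|l|\ge2$, the kernel is positive and at most half the kernel of the mode $1$. So on these modes the form is at least $\frac12\iint\Omega v^2$.
\end{proof}

\begin{proposition}\label{pair}
Let $d_*$ be large, $|\zeta_A|,|\zeta_B|\ge d_*-1$ and $\lambda=0$. Then $F(y,g)=0$ has a unique small solution $g^1=(g^*(\zeta_A),g^*(\zeta_B))$. The function $g^*$ is smooth in $1/\zeta$ with values in every $\mathcal V^k$, and it is $O(|\zeta|^{-2})$. The operator $L_0=\dell_gF(y,g^1)$ has an inverse that is bounded on every $\mathcal V^k$. For one balanced pair with fixed centres, and all $g$ small in $H^4$,
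\begin{equation}\label{max}
E(g^*)-E(g)\ge c\,|g-g^*|_\mu^2 .
\end{equation}
\end{proposition}

\begin{proof}
By scaling it is enough to treat the pair $A$. The equations $\Pi\psi_j=0$ are smooth in $1/\zeta$, and they hold at $1/\zeta=0$, $g=0$. Their linearization there is $-\kappa_j(\Omega-G_0)$. This is an isomorphism plus a compact operator. If $v$ is in its kernel, then $v=0$ $\mu$-a.e.\ by Lemma \ref{coercive}, so $G_0v=0$ and $v=0$. The implicit function theorem in $\mathcal V^4$ now gives $g^*$, and the forcing is $O(|\zeta|^{-2})$.

Since $\dell_\theta\psi_j$ is tangent to the manifold \eqref{com}, the equation $F=0$ implies $\dell_\theta\psi_j=0$. So the contours are level curves of the relative stream function, labelled by their area. That function has nonzero radial derivative and is two derivatives smoother than $\eta$. Hence $\eta\in C^\infty$. The linearization of $\Pi\psi$ at $g^*$ is multiplication by the nonvanishing functions $-a_j$, followed by $\Pi$, plus a compact operator. It is injective, so it is invertible on every $\mathcal V^k$. This gives the claims on $L_0$ and the smooth dependence on $\zeta$.

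The first variation of $2\pi E$ is $\sum_j\kappa_j\iint\Psi(\xi_j+z_j)\,\eta_j'\,d\theta\,d\mu$. It vanishes at $g^*$, because $\iint z_j\eta_j'\,d\theta\,d\mu=0$ for variations $\eta'_j$ tangent to \eqref{com}. By Lemma \ref{smooth}, the second variation at any small $g$ is a small perturbation, in $L^2(d\theta\,d\mu)$, of minus the form in Lemma \ref{coercive}. This proves \eqref{max}.
\end{proof}

By \eqref{slow}, the two cores of this solution have the same velocity. Taking $\zeta=id$ gives the travelling wave \eqref{Ud}. By uniqueness it is even in $x_1$ and odd in $x_2$. Its speed and its energy $\mathcal E(d)=E[U_d]$ satisfy
\begin{equation}\label{speed}
d\,c(d)=1+O(d^{-2}),\qquad \mathcal E(d)=\log d+\text{const}+O(d^{-2}),
\end{equation}
and the remainders are smooth functions of $1/d$.

\section{Adiabatic Theory for Two Distant Pairs}\label{secadiab}

We work in a set
\[
\mathcal Y=\{d_*-1\le|\zeta_A|,|\zeta_B|\le d^*,\ \lambda\le\lambda_0\}.
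\]
The number $d_*$ is large, depending only on $W$, and $d^*$ is arbitrary. Unless we say otherwise, $\lambda_0$ and all constants may depend on $\alpha$, $\varrho$, $d^*$ and the indices $k,n$ below.

\subsection{The Slow Manifold}
For a smooth function of $y$, the bound $O(\lambda^n)$ means vanishing to order $n$ on $\{\lambda=0\}$. By \eqref{slow}, the operation $f\mapsto\dell_yf\cdot S$ sends $O(\lambda^n)$ to $O(\lambda^{n+1})$, and it preserves the class $O(|w|^2\lambda)$.

\begin{lemma}\label{manifold}
For each $n\ge1$ there is $g^n(y)$, smooth in $y$ and $\varrho\in[0,1]$ with values in every $\mathcal V^k$, such that
\[
R^n:=F(y,g^n)-\dell_yg^n\cdot S(y,g^n)=O(\lambda^n),\qquad g^{n+1}-g^n=O(\lambda^n),
\]
and $g^n(y)-g^n(y^\flat)=O(|w|^2\lambda)$. At $w=0$ the components of $g^n$ on each pair depend only on the parameters of that pair, and they are equivariant under rotations and reflections.
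\end{lemma}

\begin{proof}
Start from $g^1$ and put $g^{n+1}=g^n-L_0^{-1}R^n$. The increment $\Delta$ is $O(\lambda^n)$. It changes $F$ by $L_0\Delta+O(\lambda^{n+1})$. It changes $\dell_yg\cdot S$ by $O(\lambda^{n+1})$, because $S=O(\lambda)$ for every $g$. So $R^{n+1}=O(\lambda^{n+1})$. The other properties pass from $g^n$ to $R^n$ and then to $g^{n+1}$. For reflections, note that $F$, $S$ and $L_0$ all change sign.
\end{proof}

\subsection{The Linear Problem}
The linear operator that governs $v=g-g^n(y)$ is
\[
L(y)v=\dell_gF(y,g^n)v-\dell_yg^n\cdot\dell_gS(y,g^n)v .
\]
By Lemma \ref{smooth},
\begin{equation}\label{L}
(Lv)_j=-\Pi\dell_\theta\big(a_jv_j-\kappa_jG_jv_j\big)+(\mathcal Rv)_j ,
\end{equation}
where $G_j=G_{\eta_j}$ and $\mathcal R$ is regular. Set $\kappa_A=1$ and $\kappa_B=\alpha$. At $\lambda=0$ the operator $L$ is block diagonal in the two pairs. On the pair $P\in\{A,B\}$ we then have $a_j/\kappa_j=\Omega+O(d_*^{-1})$, $G_j=G_0+O(d_*^{-1})$ and $\mathcal R=O(\kappa_Pd_*^{-1})$.

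Let $\mathcal H$ be the complexified completion of $(\mathcal V^0)^4$ for the norm
\[
|v|^2=\sum_j\sum_{l\ne0}\frac1{|l|}\int|v_{j,l}(r)|^2\,d\mu(r),
\]
where $v_{j,l}$ are the Fourier coefficients in $\theta$. Lemma \ref{smooth} with $l=0$ shows that $\dell_\theta G_j$ is bounded on $\mathcal H$. In the next lemma a dot denotes the derivative $\dell_y(\cdot)\cdot S(y,g^n)$.

\begin{lemma}\label{invariant}
For $n\ge2$ there is a smooth family $N=N_y$ of quadratic forms on the real elements of $\mathcal H$ such that, for smooth $v$,
\begin{equation}\label{Ninv}
c|v|^2\le N(v)\le C|v|^2,\qquad |\dot N(v)+2N(Lv,v)|\le C\lambda^n|v|^2 .
\end{equation}
There is also a family satisfying \eqref{Ninv} with $\lambda$ in place of $\lambda^n$, for which $c,C$ are independent of $n$ and $\varrho$, and $\lambda_0$ is independent of $\varrho$.
\end{lemma}

\begin{proof}
\noindent\textbf{Step I: An almost invariant bilinear form.}
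A tangent vector $(\xi',\eta')$ produces the normal displacement $\mathbf n_j=\eta_j'+\ve_j^{-1}\dell_\theta\Im(\overline{\xi_j'}z_j)$ of the contours. For two tangent vectors define
\begin{align*}
\Sigma&=\sum_j\kappa_j\ve_j^4\iint(\dell_\theta^{-1}\mathbf n_j)\,\tilde{\mathbf n}_j\,d\theta\,d\mu\\
&=\sum_j\Big[\kappa_j\ve_j^4\iint(\dell_\theta^{-1}\eta_j')\,\tilde\eta_j'\,d\theta\,d\mu+2\pi\kappa_j\ve_j^2\Im\big(\overline{\xi_j'}\tilde\xi_j'\big)\Big].
\end{align*}
The cross terms vanish because $\iint z_j\eta_j'\,d\theta\,d\mu=0$. The second expression shows that $\Sigma$ is closed. The Euler vector field has $\mathbf n_j=\ve_j^{-2}\dell_\theta[\Psi(\xi_j+\ve_jz_j)]$, so its contraction with $\Sigma$ is $2\pi\,dE$. Hence the Lie derivative of $\Sigma$ along this field is zero.

Use the coordinates $(\xi,v)$, and write this identity at $v=0$. There the $v$-component of the vector field is $R^n$, and its derivative is $(\xi',v')\mapsto\dell_\xi R^n\xi'+Lv'$. Both $R^n$ and $\dell_\xi R^n$ are $O(\lambda^n)$. All parts of $\Sigma$ other than the constant form $\sum\kappa_j\ve_j^4\iint(\dell_\theta^{-1}v_j)\tilde v_j$ have finite rank and smooth kernels. So, up to a bounded error $O(\lambda^n)$, the form $\Sigma$ is preserved by a triangular linear system that leaves $\{v'=0\}$ invariant and acts by $L$ on the quotient.

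The block $\Sigma_{\xi\xi}$ is invertible, since $\dell_\zeta g^*$ is small. Let
\[
\Sigma^\perp=\Sigma_{vv}-\Sigma_{v\xi}\Sigma_{\xi\xi}^{-1}\Sigma_{\xi v}
\]
be the restriction of $\Sigma$ to the $\Sigma$-orthogonal complement of $\{v'=0\}$. When we differentiate it, variations in the $\xi$ directions drop out by orthogonality. Therefore
\begin{equation}\label{Sinv}
\dot\Sigma^\perp(v,\tilde v)+\Sigma^\perp(Lv,\tilde v)+\Sigma^\perp(v,L\tilde v)=O(\lambda^n)|v||\tilde v| .
\end{equation}
At $\lambda=0$ we have $\Sigma^\perp=\Sigma_A\oplus\alpha\varrho^4\Sigma_B$. Each $\Sigma_P$ is the sum over its two cores of $\operatorname{sgn}\kappa_j\iint(\dell_\theta^{-1}v_j)\tilde v_j$, plus a finite-rank form of size $O(d_*^{-1})$.

\medskip\noindent\textbf{Step II: An almost invariant splitting.}
Let $\mathcal H_+$ consist of the modes with $l\kappa_j>0$, and let $\mathcal H_-$ be its complex conjugate. Since $L$ is real,
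\[
iL=\begin{pmatrix}\sB&\sC\\-\bar\sC&-\bar\sB\end{pmatrix}\quad\text{on }\mathcal H_+\oplus\mathcal H_- .
\]
By \eqref{L}, the form $\langle\sB v,v\rangle_{\mathcal H}$ is a fixed positive multiple of
\[
\sum_j\iint\big(|a_j||v_j|^2-|\kappa_j|\bar v_jG_jv_j\big)\,d\theta\,d\mu ,
\]
up to the small contribution of $\mathcal R$. By Lemma \ref{coercive} it is bounded and coercive in the norm $|\cdot|_\mu$. It is smooth in $y$, with a fixed form domain. So $\sB$ generates an exponentially decaying analytic semigroup $e^{-t\sB}$ on $\mathcal H_+$. The resolvent formula shows that the $y$-derivatives of $e^{-t\sB}$ also decay exponentially in operator norm \cite[Chapters VI, VII, IX]{Kato}.

The operator $\sC$ is bounded. Indeed, multiplication by $a_j$ connects modes $l,l'$ of opposite sign through its Fourier coefficient of order $|l|+|l'|$. At $\lambda=0$ the norm of $\sC$ on the pair $P$ is $O(\kappa_Pd_*^{-1})$.

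We seek a small operator $\sX(y):\mathcal H_+\to\mathcal H_-$ with
\begin{equation}\label{ric}
\sX\sB+\bar\sB\sX+\bar\sC+\sX\sC\sX+i\dot\sX=O(\lambda^n).
\end{equation}
Write $\sX=\int_0^\infty e^{-t\bar\sB}\sY e^{-t\sB}\,dt$, so that $\sX\sB+\bar\sB\sX=\sY$. Then \eqref{ric} is an equation between bounded operators, with unknown $\sY$.

At $\lambda=0$, the map $\sY\mapsto\sX$ has norm at most $C/(\kappa_P+\kappa_{P'})$ on the block $(P,P')$. So for large $d_*$ the contraction principle gives a block diagonal solution $\sY^1$, with $\sX=O(d_*^{-1})$. The linearization at $\sY^1$ is a small perturbation of the identity on each of the four blocks. The iteration of Lemma \ref{manifold} now gives \eqref{ric}. The identity $\bar\sB\sX=\sY-\sX\sB$ shows that $\sX$ is also small as a map between the domains of $\sB$ and $\bar\sB$.

Let $\sP$ be the projection onto the graph of $\sX$ along the conjugate graph. It preserves the domain of $L$. Equation \eqref{ric} says that both graphs are invariant under $v_t=Lv$ up to $O(\lambda^n)$. Thus
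\begin{equation}\label{Pinv}
\dot\sP-[L,\sP]=O(\lambda^n)\quad\text{in operator norm.}
\end{equation}

\medskip\noindent\textbf{Step III: Conclusion.}
For real $v$ put $N(v)=i\Sigma^\perp(\sP v,\overline{\sP v})$. We have $v=\sP v+\overline{\sP v}$, and $\sP v$ lies in the graph of the small operator $\sX$. Since $l\kappa_j>0$ on $\mathcal H_+$, the description of $\Sigma^\perp$ in Step I shows that $N(v)$ is comparable to $|v|^2$. The second bound in \eqref{Ninv} follows from \eqref{Sinv} and \eqref{Pinv}.

For the last claim, use $\sY^1$ in place of $\sY$, and the form $\Sigma_A\oplus\Sigma_B$ at $\lambda=0$ in place of $\Sigma^\perp$. The left-hand side of \eqref{Sinv} is still a bounded form, because the terms $\dell_\theta(a_jv_j)$ cancel in it. This form and the left-hand side of \eqref{ric} are smooth in $y$ and $\varrho\in[0,1]$, and they vanish at $\lambda=0$. So they are $O(\lambda)$ uniformly in $\varrho$. Since $g^n-g^2=O(\lambda^2)$, the constants do not depend on $n$ once $\lambda_0$ is decreased.
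\end{proof}

\subsection{The Nonlinear Problem}

\begin{proposition}\label{stab}
Let $k\ge4$. Let $(y,g)$ be a smooth solution of \eqref{system}, and suppose that $v=g-g^n(y)$ vanishes at $t=0$.

\smallskip\noindent
{\rm(i)} Let $M\ge1$. If $n\ge n(k,M)$ and $\bar\lambda$ is small, then $\|v\|_{H^k}\le\bar\lambda^M$ as long as $y\in\mathcal Y$, $\lambda\le\bar\lambda$ and $|t|\le\bar\lambda^{-M}$.

\smallskip\noindent
{\rm(ii)} Let $c_1\in(0,1)$. For all large $n$ there is $T_0$ such that, for $t\le0$, we have $\|v\|_{H^k}\le|w|^3$ as long as
\[
y\in\mathcal Y,\qquad |D|\ge T_0,\qquad c_1\le\tfrac d{dt}|D|\le c_1^{-1},\qquad\lambda\le3|w| .
\]
Neither $T_0$ nor the lower bound on $n$ depends on $\varrho$.

\smallskip\noindent
In both cases the Euler solution keeps the form \eqref{ansatz}.
\end{proposition}

\begin{proof}
In case (i) take $\Theta=\bar\lambda^{-M}$, $n\ge M$, and the first form $N$ of Lemma \ref{invariant}. In case (ii) take $\Theta=|D|$ and the second form. In both cases $|\dot\Theta|\le C$, and the error in \eqref{Ninv} is at most $C\Theta^{-1}|v|^2$. We write $\|\cdot\|$ for the $H^k$ norm and work while $\|v\|$ is small. In case (ii), constants written $C$ are independent of $n$ and $\varrho$, and constants written $C_n$ are independent of $\varrho$.

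\medskip\noindent\textbf{Step I: The low norm.}
We have $\dot y=S(y,g^n)+O(|v|+\|v\|^2)$, and $v_t=Lv+R^n+O(\|v\|^2)$ in $\mathcal H$. Hence
\begin{equation}\label{low}
\big|\tfrac d{dt}N^{1/2}\big|\le C\Theta^{-1}N^{1/2}+C_n(\lambda^n+\|v\|^2).
\end{equation}

\medskip\noindent\textbf{Step II: The high norm.}
We treat one core and drop its index. Let $\bar\eta$ be the contour function given by $g^n(y(t))$, and let $\bar a$, $\bar\psi$ be the corresponding functions in \eqref{ab}. In every $C^l$ norm,
\begin{equation}\label{etabar}
\dell_t\bar\eta=\dell_\theta\bar\psi+O(\lambda^n+|v|+\|v\|^2).
\end{equation}
Put $\tilde\eta=\eta-\bar\eta$. Its norm, summed over the cores, is comparable to $\|v\|$. We apply Taylor's formula to the smooth maps $a,b$ in \eqref{ab}, and identify the linear terms by Lemma \ref{smooth}. This gives
\[
\dell_t\tilde\eta+\dell_\theta(\bar a\tilde\eta)+(a-\bar a)\dell_\theta\tilde\eta=h,
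\]
with $\|a-\bar a\|\le C\|v\|$ and
\[
\|h\|\le C\big(|v|+\|W'\tilde\eta\|_{H^{k-1}}\big)+C_n(\lambda^n+\|v\|^2).
\]

Let $f=r+\dell_r\bar\eta>0$. Differentiating \eqref{etabar} in $r$ and using \eqref{ab}, we find
\[
\dell_tf+\dell_\theta(\bar af)=O(\lambda^n+\|v\|).
\]
Thus the measure $f\,d\theta$ is almost invariant under $\mathcal T=\dell_t+\bar a\dell_\theta$. With $\mathcal Z=f^{-1}\dell_\theta$ we have
\[
[\mathcal T,\mathcal Z]=O(\lambda^n+\|v\|)\dell_\theta,\qquad[\mathcal T,\dell_r]=-(\dell_r\bar a)f\mathcal Z .
\]
Define, with a sum over the cores understood,
\[
\tn{\tilde\eta}^2=\sum_{i+l\le k}\Theta^{-2i}\iint\big|\dell_r^i\mathcal Z^l(\tilde\eta/f)\big|^2f\,dr\,d\theta .
\]
Then $c\tn{\tilde\eta}\le\|v\|\le C\Theta^k\tn{\tilde\eta}$.

Commuting $\mathcal T$ with $\dell_r^i\mathcal Z^l$ produces two kinds of terms, both of order at most $i+l$. The first kind contains fewer than $i$ derivatives in $r$, and so gains a factor $\Theta^{-1}$. The second kind has coefficients $O(\lambda^n+\|v\|)$. The term $(a-\bar a)\dell_\theta\tilde\eta$ is handled by the usual Sobolev commutator estimate. No boundary terms appear, since all transport is in $\theta$. We obtain
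\begin{equation}\label{high}
\big|\tfrac d{dt}\tn{\tilde\eta}\big|\le C\Theta^{-1}\tn{\tilde\eta}+C\|h\|+C_n\Theta^{2k}(\lambda^n+\|v\|)\tn{\tilde\eta}.
\end{equation}
Now $\|W'\tilde\eta\|_{H^{-1}}\le C(|v|+\|v\|^2)$. Interpolating between $H^{-1}$ and $H^k$ gives
\begin{equation}\label{interp}
\|W'\tilde\eta\|_{H^{k-1}}\le\Theta^{-1}\tn{\tilde\eta}+C\Theta^{k(k+1)}(|v|+\|v\|^2).
\end{equation}

\medskip\noindent\textbf{Step III: Closing the estimate.}
Let $\mathcal M=\tn{\tilde\eta}+\Theta^{k(k+1)+1}N^{1/2}$ and $\beta=k^2+3k+1$. By \eqref{low}, \eqref{high} and \eqref{interp},
\[
|\dot{\mathcal M}|\le C\Theta^{-1}\mathcal M+C_n\Theta^\beta(\lambda^n+\mathcal M^2),\qquad\mathcal M(0)=0 .
\]
We argue by continuity, assuming $C_n\Theta^{\beta+1}\mathcal M\le1$.

In case (i), $\Theta$ is constant and $|t|\le\Theta$. Gronwall's inequality gives $\mathcal M\le C_n\Theta^{\beta+1}\bar\lambda^n$.

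In case (ii), we use $\Theta$ as the independent variable. With $C'$ independent of $n$, and $n>\beta+C'+1$, we get
\[
\mathcal M\le C_n\int_\Theta^\infty(\Theta'/\Theta)^{C'}(\Theta')^{\beta-n}\,d\Theta'\le C_n\Theta^{\beta+1-n}.
\]
For large $n$, either bound improves the assumption and gives the claim, since $\|v\|\le C\Theta^k\mathcal M$. The contours stay close to $\bar\eta$ in $C^1$, so they remain graphs.
\end{proof}

\section{Interaction of the Two Pairs}\label{secint}

Fix $d_0>d_1\ge d_*$ and $\varrho\in(0,1]$, and let $\alpha$ be small depending only on $W,d_0,d_1$. We let $\gamma\to0^+$, with $\delta=\gamma^{10}$. Constants may depend on all the fixed quantities, and all $o(1)$ terms are uniform.

\subsection{The Reduced Equations}
We place the origin so that $\int x\omega=0$. Let
\[
p=(1+\delta)\zeta_A,\qquad q=(\nu+\gamma)\varrho\,\zeta_B,\qquad m=|q|,\qquad\mathbf e=-ip/|p| .
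\]
Then $\int x\omega_A=2\pi(\delta\xi_2+p)$ and $\int x\omega_B=2\pi(\gamma\xi_4+q)$. With $X=(\gamma+\delta)\xi_2$ and $Z=\gamma D$, this gives
\begin{equation}\label{ZX}
Z=X+p+q .
\end{equation}

Put $m_0=\nu\varrho d_*$. Define a decreasing function $d(m)$, and then $m_1$, by
\[
\mathcal E(d(m))+\nu^2\mathcal E\Big(\frac m{\nu\varrho}\Big)=\mathcal E(d_0)+\nu^2\mathcal E(d_*),\qquad d(m_1)=d_1 .
\]
Our aim is to drive $m$ from $m_0$ to $m_1$. Set
\[
\ell(m)=\frac{d(m)^2+m^2-(d_0-m_0)^2}{2d(m)} .
\]
By \eqref{speed}, $d_0-d(m)\le Cd_0\nu^2m/m_0$, and $\nu^2/m_0\le\alpha/d_*$. So for small $\alpha$,
\begin{equation}\label{ell}
-\frac m4\le\ell(m)\le\frac{m^2+2d_0m_0}{2d(m)}\qquad\text{on }[m_0,m_1].
\end{equation}

We use the one-parameter family of data
\begin{equation}\label{data}
\zeta_A=id_s,\quad\zeta_B=-is,\quad D=\gamma^{-1/3},\quad g=g^n(y),\qquad s\in[d_*,d_*+\gamma^{1/2}].
\end{equation}
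Here $d_s=d_0+O(\gamma^{1/2})$ is chosen, by the implicit function theorem, so that $E[\omega]$ does not depend on $s$.

We apply Proposition \ref{stab}(i) with $M=301$, $\bar\lambda=C\gamma^{1/3}$ and $d^*=d_0+m_1/(\nu\varrho)+1$. It gives $\|v\|_{H^k}\le\gamma^{100}$ as long as
\begin{equation}\label{boot}
0\le t\le\gamma^{-15},\qquad|D|\ge\tfrac12\gamma^{-1/3},\qquad\operatorname{dist}(m,[m_0,m_1])=o(1).
\end{equation}
Note that conservation of energy gives $|p|=d(m)+o(1)$ under these conditions, so $y$ stays in $\mathcal Y$. We work under \eqref{boot}, and the lemmas below show that it persists. Errors due to $v$ are smaller than every error displayed.

Conservation of $(\gamma+\delta)\frac1{2\pi}\int|x|^2\omega$, evaluated on \eqref{data}, gives
\begin{equation}\label{ang}
\gamma\delta|D|^2+2(\gamma p-\delta q)\cdot D=|p+q|^2-(d_0-m_0)^2+o(1).
\end{equation}
In particular, $|D|\le C/\delta$ and $|p\cdot D|\le C(\gamma^{-1}+\delta|D|^2)$.

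At $w=0$, the symmetries in Lemma \ref{manifold} give $\dot\xi_2=-i\fa(|p|)p$ and $\dot\xi_4=-i\fb(m)q$. The functions $\fa,\fb$ are real, and smooth also in $\delta$ and $\gamma$. At $\delta=\gamma=0$, \eqref{speed} gives
\begin{equation}\label{disp}
\fa=|p|^{-2}\big(1+O(d_*^{-2})\big),\qquad\fb=\nu^2m^{-2}\big(1+O(d_*^{-2})\big),
\end{equation}
and the same remainders hold after applying $|p|\dell_{|p|}$ or $m\dell_m$ to them. For small $\alpha$ we have $\fb m\le\fa|p|/10$.

The derivatives of $\int x\omega_A$ and $\int x\omega_B$ are exactly $\int u_B\omega_A$ and $\int u_A\omega_B$, where $u_A,u_B$ are the velocities induced by the two pairs. We expand the Biot--Savart kernel and use $g^n(y)-g^n(y^\flat)=O(|w|^2\lambda)$. This gives
\begin{equation}\label{red}
\begin{aligned}
\dot\xi_2&=-i\fa p+i\big(\gamma\bar D^{-1}+\bar q\bar D^{-2}\big)+O(|w|^2\lambda),\\
\dot p&=i\delta\fa p-i\bar p\big(\gamma\bar D^{-2}+2\bar q\bar D^{-3}\big)+O(|w|^2\lambda^2),\\
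\dot q&=i\gamma\fb q+2i\bar p\bar q\bar D^{-3}+O(|w|^2\lambda^2),
\end{aligned}
\end{equation}
and $\dot D=\fa|p|\mathbf e+i\fb q+o(1)$.

To measure the exchange of energy we use a quantity that $B$ would conserve exactly if it were alone. Let $Y=\xi_4+q/\gamma$ be the centre of vorticity of $B$, and set
\[
J=-\frac\gamma{2\pi}\int|x-Y|^2\omega_B=j(m)+O(|w|^2\lambda),\qquad j(m)=m^2+O(\gamma)\ \text{in }C^1 .
\]
Then
\begin{equation}\label{Jdot}
\dot J=-\frac2{(2\pi)^2}\Im\iint\frac{\gamma(x-Y)}{x-x'}\,\omega_B(x)\omega_A(x')\,dx\,dx' .
\end{equation}
Here $\gamma(x-Y)=-q+\gamma(x-\xi_4)$ is bounded, and its integral against $\omega_B$ is zero. Expand the integral in powers of $w$. The first term vanishes, and the second is a multiple of $\delta$, whatever the shapes of the cores. We find
\begin{equation}\label{Jexp}
\dot J=4\Im(pq^2D^{-3})+O(|w|^3\lambda+\delta|w|^2).
\end{equation}

Finally, let $\Phi=\arg q-\arg p+\pi/2$, chosen continuously in $(s,t)$. It is the argument of $q$ in the frame where $\mathbf e=1$. A state with $|D|=\gamma^{-5/2}$ is called an \emph{exit} if $D\cdot\mathbf e>0$, and an \emph{entry} if $D\cdot\mathbf e<0$.

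\subsection{One Revolution}

\begin{lemma}\label{lap}
A solution at an exit at time $t_0$ reaches an entry, transversally, at a time $t_1\le t_0+C\gamma^{-10}$, and $|D|>\gamma^{-5/2}$ in between. Moreover
\[
J(t_1)=J(t_0)+O(\gamma^5),\qquad\Phi(t_1)-\Phi(t_0)=2\pi\gamma^{-9}\vartheta(J(t_0))+O(\gamma^{-4}),
\]
where the function $\vartheta$ does not depend on $s$ and satisfies $\vartheta'\le-c<0$.
\end{lemma}

\begin{proof}
By \eqref{ang}, there is $c_2>0$ such that $D$ is nearly parallel to $\pm\mathbf e$ when $\gamma^{-5/2}\le|D|\le c_2/\delta$. In this region $\frac d{dt}|D|$ has the sign of $D\cdot\mathbf e$, and its modulus is bounded below. So $|D|$ first increases to $c_2/\delta$. If it later falls below this value, it decreases monotonically to an entry.

On such a path, over times $O(1/\delta)$, \eqref{Jexp} gives $J=J(t_0)+O(\gamma^5)$. Let $[t_a,t_b]$ be the part of the path on which $|D|\ge\gamma^{-4}$. There $\int|w|^2\lambda\,dt=O(\gamma^5)$. So by \eqref{red},
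\[
p(t)=p(t_a)e^{i\delta\fa(t-t_a)}+O(\gamma^5),\qquad \fa=\fa(|p(t_a)|),
\]
and $\delta\xi_2+p$ is constant up to $O(\gamma^5)$. It follows that $\gamma\xi_4=-(\delta\xi_2+p+q)$ is bounded, and that
\[
\delta D(t)=p(t_a)\big(1-e^{i\delta\fa(t-t_a)}\big)+O(\gamma^5).
\]
Thus $|D|$ does return below $c_2/\delta$, and $\delta\fa(t_b-t_a)=2\pi+O(\gamma^5)$.

On $[t_a,t_b]$ the interaction energy of the two pairs is $O(\gamma^5)$. The total energy is independent of $s$. So, up to $O(\gamma^5)$, both $m$ and $|p|$ are functions of $J(t_0)$ alone. The first has positive derivative and the second has negative derivative. By \eqref{disp}, the ratio $\vartheta=\fb/\fa$ then satisfies $\vartheta'\le-c$.

By \eqref{red}, the increment of $\Phi$ on $[t_a,t_b]$ is $2\pi(\gamma/\delta)\vartheta(1+O(\gamma^5))+O(1)$. The rest of $[t_0,t_1]$ has length $O(\gamma^{-4})$ and contributes $O(\gamma^{-3})$.
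\end{proof}

\subsection{One Encounter}
Let $\tau=\gamma t$, and use primes for $\tau$-derivatives. Where $|Z|\ge c$, the system \eqref{red} reads
\begin{equation}\label{scaled}
\begin{aligned}
X'&=-i\fa p+i\gamma^2\big(\bar Z^{-1}+\bar q\bar Z^{-2}\big),\\
p'&=-i\gamma^2\bar p\big(\bar Z^{-2}+2\bar q\bar Z^{-3}\big),\\
q'&=i\fb q+2i\gamma^2\bar p\bar q\bar Z^{-3},
\end{aligned}
\end{equation}
up to errors $O(\gamma^3|Z|^{-2}+\gamma^9)$. The \emph{free system} is obtained by dropping the errors and the terms with the factor $\gamma^2$, and taking $\fa$ at $\delta=0$. We keep the dependence of $\fb$ on $\gamma$.

Along a free solution, $Z\cdot\mathbf e$ increases at a rate bounded below. Given an entry, let $\varphi$ be the value of $\Phi$ at the zero of $Z\cdot\mathbf e$ on the free solution through it. Then $\varphi$ is a continuous function of the entry, and $\varphi=\Phi+O(\gamma^{-3/2})$.

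\begin{lemma}\label{kick}
There is a continuous function $K(m,\varphi)$ on $[m_0,m_1]\times[\frac\pi6,\frac{5\pi}6]$, independent of $\gamma$, with the following property. If an entry has $\varphi\in[\frac\pi6,\frac{5\pi}6]$ modulo $2\pi$, then the solution reaches an exit, transversally, within a time $O(\gamma^{-5/2})$. On the way $|D|\ge c/\gamma$, and $J$ changes by
\[
\gamma^4\big(K(m,\varphi)+o(1)\big).
\]
Here $m$ is replaced by the nearest point of $[m_0,m_1]$.
\end{lemma}

\begin{proof}
\noindent\textbf{Step I: The trajectory.}
Rotate so that $\mathbf e=1$, and let $\tau=0$ be the zero of $Z\cdot\mathbf e$ on the free solution. There $Z=ih$ with $h$ real. By \eqref{ZX}, the free system conserves $2p\cdot Z-|p+q|^2$. So \eqref{ang} and \eqref{ell} give
\[
h=\ell(m)+m\sin\varphi+o(1)\ge m/5 .
\]
Hence $|Z|\ge c(1+|\tau|)$ on the free solution.

As long as a bound of this form holds for the true solution, \eqref{scaled} shows that $p$ and $m$ vary by $O(\gamma^2)$ over times $O(\gamma^{-3/2})$. Then $X$ and $q$ deviate from their free values at a rate $O(\gamma^2)$, and so by $O(\gamma^{1/2})$ in total. By continuity the bound persists until an exit is reached.

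We now compare instead with the free solution that agrees with the true one at the true zero of $Z\cdot\mathbf e$, which we call $\tau=0$. Its parameters $h$ and $\varphi$ differ from the previous ones by $o(1)$. The difference between the true and free values of $(X,p,q)$, divided by $\gamma^2$, is $O(1+|\tau|)$. As $\gamma\to0$, it approaches locally uniformly the solution $(\tilde X,P,Q)$ of
\begin{equation}\label{var}
\begin{aligned}
\tilde X'&=-i\,\dell_p(\fa p)P+i\big(\bar Z^{-1}+\bar q\bar Z^{-2}\big),\\
P'&=-i\bar p\big(\bar Z^{-2}+2\bar q\bar Z^{-3}\big),\\
Q'&=i\,\dell_q(\fb q)Q+2i\bar p\bar q\bar Z^{-3},
\end{aligned}
\end{equation}
with zero data at $\tau=0$. Here $\dell_p,\dell_q$ are real differentials. The coefficients are taken on the free solution with $\gamma=0$ and
\[
p=id(m),\qquad q(0)=me^{i\varphi},\qquad Z(0)=i(\ell(m)+m\sin\varphi).
\]

\medskip\noindent\textbf{Step II: The first order vanishes.}
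Let $\omega_A^\flat,\omega_B^\flat$ have the shapes $g^n(y^\flat)$, with $\delta=0$. Define
\[
\mathcal K(Z,p,q)=-\frac2{(2\pi)^2\gamma^3}\iint\frac{\gamma(x-Y)}{x-x'}\,\omega_B^\flat(x)\omega_A^\flat(x')\,dx\,dx' .
\]
By the expansion leading to \eqref{Jexp}, $Z^3\mathcal K$ is a smooth function of $(p,q,\gamma,\gamma/Z)$, equal to $4pq^2$ at $\gamma=0$. The true shapes differ from these by $O(\gamma^3)$, and shapes enter \eqref{Jdot} only at order $|w|^3+\delta|w|^2$. So
\begin{equation}\label{Jprime}
J'=\gamma^2\Im\mathcal K+O(\gamma^5|Z|^{-2}).
\end{equation}

We claim that $\int_\R\mathcal K\,d\tau=0$ along the free solution. In the free motion $\omega_A^\flat$ translates with speed $V=\fa|p|$, and $\omega_B^\flat$ rotates rigidly about $Y$. Follow a point $x'$ of the first and a point $x$ of the second. Then $\gamma(x-Y)=e^{i\fb\tau}x_0$ with $|x_0|=m+O(\gamma)$, and
\[
\gamma(x'-x)=ih+V\tau-(e^{i\fb\tau}-1)x_0+O(\gamma),
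\]
where the last term does not depend on $\tau$.

For $\Im\tau\ge0$ we have $|e^{i\fb\tau}-1||x_0|\le V|\tau|/5$ and $|ih+V\tau|\ge\max(h,V|\tau|)$. Hence $|\gamma(x'-x)|\ge c(1+|\tau|)$ there. So $\mathcal K$ extends holomorphically to the upper half plane. It is $O(|\tau|^{-2})$ there, because $\int\omega_A^\flat=0$. Cauchy's theorem proves the claim.

\medskip\noindent\textbf{Step III: The second order.}
The part of the free integral that lies before the entry or after the exit is $O(\gamma^3)$. By \eqref{Jprime} and Step II, the change of $J$ is therefore
\[
\gamma^2\Im\int\big(\mathcal K_{\rm true}-\mathcal K_{\rm free}\big)\,d\tau+O(\gamma^5).
\]
By Step I the integrand is $O(\gamma^2(1+|\tau|)^{-2})$. Dominated convergence and \eqref{ZX} give the lemma, with
\begin{equation}\label{K}
K=4\Im\int_\R\Big(\frac{q^2P+2pqQ}{Z^3}-\frac{3pq^2(\tilde X+P+Q)}{Z^4}\Big)\,d\tau .
\end{equation}
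The convergence is uniform because the parameters range over a compact set.
\end{proof}

\begin{lemma}\label{sign}
If $d_*$ is large and $\alpha$ is small, then $K(m,\cdot)$ takes both signs, for every $m\in[m_0,m_1]$.
\end{lemma}

\begin{proof}
The number $m_1$ is very large when $\alpha$ is small, so we need estimates that are uniform in $m$. In this proof, constants depend only on $W$ unless indicated.

Divide $X,p,q,\ell$ by $|p|$ and $\tau$ by $|p|^2$. This preserves the form of \eqref{disp} and \eqref{var}, and multiplies $K$ by a positive number. We may thus assume $p=i$. By \eqref{ell}, for small $\alpha$ the quantity $h=\ell+m\sin\varphi$ satisfies
\begin{equation}\label{hb}
h\ge\frac m4,\qquad\ell\le\frac{m^2}2+\frac14,\qquad\fb h\le C(d_0,d_1)\,\alpha .
\end{equation}
Put
\[
\tau=h\hat\tau,\quad Z=h\hat Z,\quad q=m\hat q,\quad P=h^{-1}\hat P,\quad Q=mh^{-2}\hat Q,\quad a=m/h\in(0,4].
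\]
Then $K=m^2h^{-3}(K_1+K_2/h)$, where
\begin{align*}
K_1&=4\Im\int\big(\hat q^2\hat P\hat Z^{-3}-3i\hat q^2\tilde X\hat Z^{-4}\big)\,d\hat\tau,\\
K_2&=4\Im\int\big(2i\hat q\hat Q\hat Z^{-3}-3i\hat q^2(\hat P+a\hat Q)\hat Z^{-4}\big)\,d\hat\tau .
\end{align*}
With $f=\hat Z^{-1}+a\hat q\hat Z^{-2}$, the system \eqref{var} becomes
\[
\frac{d\tilde X}{d\hat\tau}=-i\dell_p(\fa p)\hat P+i\bar f,\quad
\frac{d\hat P}{d\hat\tau}=-\overline{\hat Z^{-2}+2a\hat q\hat Z^{-3}},\quad
\frac{d\hat Q}{d\hat\tau}=ih\dell_q(\fb q)\hat Q+2\overline{\hat q\hat Z^{-3}} .
\]
The homogeneous equation for $\hat Q$ is a rotation and a shear, both with rate $O(\fb h)$. So we have the uniform bounds
\[
|\hat Z|\ge c(1+|\hat\tau|),\qquad|\hat P|\le C,\qquad|\hat Q|+|\tilde X|\le C(1+|\hat\tau|).
\]
By dominated convergence, $K_1$ and $K_2$ converge as $(d_*^{-1},\fb h)\to0$, uniformly in $(a,\varphi)$.

In the limit, $\hat q=e^{i\varphi}$, $\hat Z=\hat\tau+i$ and $\dell_p(\fa p)\hat P=\overline{\hat P}$. A solution of the limiting system is
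\[
\hat P=\bar f,\qquad\hat Q=-\overline{\hat q\hat Z^{-2}},\qquad\frac{d\tilde X}{d\hat\tau}=i(\bar f-f).
\]
Any other solution differs by constants in $\hat P,\hat Q$ and an affine function in $\tilde X$. Terms holomorphic in the upper half plane do not contribute to the integrals. We use
\[
\int\frac{d\hat\tau}{\hat Z^3\overline{\hat Z}}=-\frac\pi4,\qquad
\int\frac{d\hat\tau}{\hat Z^3\overline{\hat Z}^2}=-\frac{3\pi i}8,\qquad
\int\frac{d\hat\tau}{\hat Z^4\overline{\hat Z}}=\frac{\pi i}8 .
\]
Integrating the term with $\tilde X$ by parts, we obtain the limit
\[
K_1=8\Im\Big(\hat q^2\int\bar f\hat Z^{-3}d\hat\tau\Big)=-\pi\cos\varphi\,(4\sin\varphi+3a).
\]
In $K_2$ the first integral is real, and $\hat P+a\hat Q=1/\overline{\hat Z}$. So the limit is $K_2=3\pi\sin\varphi\cos\varphi$. Therefore
\begin{equation}\label{Kfinal}
K=-\frac{\pi m^2}{h^4}\Big(\cos\varphi\;\mathfrak p(\sin\varphi)+\epsilon\,(1+h)\Big),\qquad\mathfrak p(t)=4mt^2+(4\ell-3)t+3m,
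\end{equation}
where $\epsilon$ is uniformly small when $d_*$ is large and $\alpha$ is small.

All norms on quadratic polynomials are equivalent, so $\max_{[1/2,3/4]}|\mathfrak p|\ge c(m+|4\ell-3|)$. If $|4\ell-3|\le1$, then $\frac12\le\ell\le1$, and \eqref{hb} gives $m^2\ge\frac12$. So in all cases the maximum is at least $c(1+m+|\ell|)\ge c(1+h)$, with an absolute constant $c$.

Let $t$ be a point where the maximum is attained. The two angles with $\sin\varphi=t$ have the same $h$ and opposite cosines, of modulus at least $\frac12$. By \eqref{Kfinal}, they give values of $K$ of opposite sign.
\end{proof}

\section{Proof of the Main Theorem}\label{secproof}

By Lemma \ref{sign} and compactness, there is $K_0>0$ such that $\max K(m,\cdot)\ge10K_0$ and $\min K(m,\cdot)\le-10K_0$ for all $m\in[m_0,m_1]$.

\medskip\noindent\textbf{Step I: Selection of the phases.}
We construct nested closed intervals $I_1\supset I_2\supset\cdots$ of values of $s$ with the following properties, where $C$ does not depend on $l$.
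\begin{itemize}
\item For $s\in I_l$ the solution reaches its $l$-th exit at a time $t_l(s)\le Cl\gamma^{-10}$, which is continuous in $s$. It satisfies \eqref{boot} until then.
\item The image of $I_l$ under $s\mapsto J(t_l)$ is $[j_l,j_l+K_0\gamma^4]$, where $j_1=m_0^2+o(1)$ and $j_{l+1}=j_l+2K_0\gamma^4$.
\item The oscillation of $\Phi(t_l)$ on $I_l$ is at most $C\gamma^{-3/2}$.
\end{itemize}

Starting from \eqref{data}, the quantity $D\cdot\mathbf e$ increases at a rate bounded below until the first exit. By \eqref{Jexp}, $J$ changes by $O(\gamma^{2/3})$ on the way, and $\Phi$ changes by $O(\gamma^{-3/2})$. The initial oscillation of $J$ in $s$ is at least $c\gamma^{1/2}$. So $I_1$ exists.

Suppose that $I_l$ has been found and $j_l<m_1^2$. By Lemma \ref{lap}, the phase at the next entry is a continuous function of $s\in I_l$, and
\[
\varphi(s)=2\pi\gamma^{-9}\vartheta(J(t_l))+\text{const}+O(\gamma^{-4}).
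\]
Its oscillation is at least $c\gamma^{-5}$. So some closed subinterval is mapped by $\varphi$ onto a translate of $[\frac\pi6,\frac{5\pi}6]$ by a multiple of $2\pi$.

On this subinterval Lemma \ref{kick} applies, and $m$ is constant up to $o(1)$. Hence the continuous function $J(t_{l+1})$ takes a value below $j_l$ and a value above $j_l+9K_0\gamma^4$. It therefore maps a smaller closed interval $I_{l+1}$ onto $[j_{l+1},j_{l+1}+K_0\gamma^4]$. On $I_{l+1}$ we have $\Phi(t_{l+1})=\varphi+O(\gamma^{-3/2})$. This completes the induction.

After $O(\gamma^{-4})$ steps we reach $j_l\ge m_1^2$. The elapsed time is $O(\gamma^{-14})$, as \eqref{boot} requires. Take any $s$ in the last interval, and let $T=t_l(s)$. Then $m=m_1+o(1)$ and $|p|=d_1+o(1)$ at time $T$. By Proposition \ref{stab}(i), for any prescribed $k$ and a suitable rigid motion $\mathcal G$,
\begin{equation}\label{final}
\|\omega_A(T)-U_{d_1}\circ\mathcal G\|_{W^{k,1}\cap W^{k,\infty}}\to0\qquad\text{as }\gamma\to0 .
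\end{equation}

\medskip\noindent\textbf{Step II: Proof of (b).}
Take $\varrho=1$. At time $0$, a translate of $\omega_A$ tends to $U_{d_0}$ in every Sobolev norm as $\gamma\to0$. The functions $g^*(\zeta)$ are bounded uniformly in $\zeta$. So, for small $\gamma$, we have $\|\omega_B\|_{W^{k,1}\cap W^{k,\infty}}\le C_k\alpha$ at times $0$ and $T$, with $C_k$ depending only on $k$ and $W$. Choosing first $\alpha$ and then $\gamma$ small proves (b) for $d_0>d_1$. The case $d_1>d_0$ follows because $\omega(-\bar x,T-t)$ is also a solution.

\medskip\noindent\textbf{Step III: Proof of (a).}
Fix $\alpha$ small, with $\alpha\|W\|_{L^\infty}\ll\sigma$. We let $\varrho\to0$. For each $\varrho$ we take $\gamma$ so small that Step I applies, the error in \eqref{final} is at most $\varrho$, and $\delta_B\gamma^{-2/3}\le\varrho$. Then the second inequality in (a) holds for small $\varrho$. It remains to continue the solution backward from \eqref{data}. Constants below are independent of $\varrho$.

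Use Proposition \ref{stab}(ii) with $d^*=d_0+1$. While its conclusion holds, \eqref{slow} and Lemma \ref{manifold} give
\[
\dot\zeta_A,\ \dot\zeta_B=O(\delta_B+|w|^3),\qquad\dot D=\mathbf V(\zeta_A,\zeta_B)+O(\delta_B+|w|^2).
\]
Here $\mathbf V$ is the relative velocity of the two isolated balanced pairs. At $t=0$ it is the positive number $c(d_s)+\alpha\varrho\,c(s)$.

Integrating backward, we find that $\zeta_A$ and $\zeta_B$ change by $O(\delta_B\gamma^{-1/3}+|w|^2)$, and that $\Im D=O(\delta_B\gamma^{-2/3}+|w|)$. So the hypotheses of Proposition \ref{stab}(ii) persist down to a time $t_*<0$ at which
\[
\Re D=T_0,\qquad|\Im D|\le1,
\]
where $T_0>10d_0$ is large and independent of $\varrho$.

Since $\int\omega_A\nabla\Psi_A=0$, a uniform velocity does no work on $A$. The gradient of $u_B$ on $A$ is $O(\nu|w|^2)$. Hence on $[t_*,0]$,
\[
|\dot\zeta_A|+\Big|\frac d{dt}E[\omega_A]\Big|\le C(\delta+\nu|w|^2).
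\]
The integral of the right-hand side tends to $0$ as $\varrho\to0$. Thus $\zeta_A(t_*)\to id_0$ and $E[\omega_A(t_*)]\to\mathcal E(d_0)$. By \eqref{max}, the contours of $A$ at time $t_*$ converge in $L^2(d\theta\,d\mu)$ to those of $U_{d_0}$. They are bounded in $H^4$, so they converge uniformly on $\operatorname{supp}\mu$.

After a translation, we therefore have $\omega_A(t_*)\to U_{d_0}$ uniformly, together with the supports. Along a sequence $\varrho\to0$, the support of $\omega_B(t_*)$ shrinks to a point $x_*$ with $\Re x_*=-T_0$ and $|\Im x_*|\le d_0$.

Outside $B_{10d_0}$, the velocity of $U_{d_0}$ in its moving frame differs from $-c(d_0)$ by at most $2d_0|x|^{-2}$. So the backward trajectory of $x_*$ in this frame moves to the right, and is displaced vertically by at most $d_0$. It reaches $\dell B_{10d_0}$ after a finite time $T'$.

The vorticities $\omega(t_*)$ are bounded in $L^\infty$, have uniformly bounded supports, and converge to $U_{d_0}$ in $L^1$. By Yudovich's theory \cite[Chapter 8]{MB}, their flows converge uniformly on a time interval of length $T'$. So at time $t_*-T'$, after a further translation, $\omega_A$ converges uniformly to $U_{d_0}$ and $\omega$ is supported in $B_{11d_0}$. Also $\|\omega_B\|_{L^\infty}\le2\alpha\|W\|_{L^\infty}$. Taking $t_*-T'$ as the initial time proves (a).

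\medskip
Finally, $U_{d_1}$ is at positive $L^1$ distance from the set of rigid copies of $U_{d_0}$. So (a) implies the orbital instability, and Theorem \ref{main} is proved.\qed

\end{document}
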